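\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Example}[Proposition]{Example}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Question}[Proposition]{Question}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\bb}{\mathbf b}
\newcommand{\uu}{\mathbf u}
\newcommand{\yy}{\mathbf y}
\newcommand{\eps}{\varepsilon}

\title{Real gluing equations and non-rigidity\\ of circle maps with breaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Danciger found curves of real solutions to Thurston's gluing equations for punctured torus bundles and showed that they are parameterized by the length of the puncture. We solve a real gluing equation for an irrational foliation of a torus with several punctures, and find that the puncture lengths no longer determine the solution. This gives a negative answer to the rigidity problem for circle homeomorphisms with several breaks. Suppose that the logarithmic break sizes have non-zero sum and that at least two of them have the sign of the sum. Then for almost every rotation number and almost every combinatorial position of the breaks, there is a continuum of piecewise M\"obius maps with these data whose pairwise conjugacies are singular. Their renormalizations do not approach one another.
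\end{abstract}

\section{Introduction}

Herman \cite{H} proved that, for almost every rotation number, a smooth diffeomorphism of the circle $\TT=\RR/\ZZ$ is smoothly conjugate to a rotation. This is the model for the rigidity theorems of one-dimensional dynamics, in which the combinatorics of a map and the local type of its singularities determine the map up to smooth conjugacy. The mildest singularity is a jump in the derivative. A \emph{circle map with $d$ breaks} is an orientation preserving homeomorphism $f$ of $\TT$, with distinct labeled points $c_1,\dots,c_d$, such that $f$ is smooth with positive derivative on each of the $d$ closed arcs between these points, and such that the \emph{break sizes}
\[
u_i=\log\frac{f'(c_i+)}{f'(c_i-)}
\]
are non-zero. We write $\Lambda=u_1+\dots+u_d$, so that $-\Lambda=\int f''/f'$ is the \emph{mean nonlinearity}. Suppose the rotation number $\rho\in(0,1)$ is irrational, and let $R(x)=x+\rho$. By Denjoy's theorem \cite[Ch.~VI]{H}, there is a unique orientation preserving homeomorphism $h$ with $f=hRh^{-1}$ and $h(0)=c_1$. Put $b_i=h^{-1}(c_i)$, so $b_1=0$. We call $(\rho,\bb,\uu)$ the \emph{type} of $f$. Two maps of the same type are conjugate by a unique homeomorphism that matches their labeled breaks, and we refer to it as \emph{the} conjugacy between them.

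The \emph{rigidity problem} asks: given $\uu$, is the conjugacy between any two maps of type $(\rho,\bb,\uu)$ a $C^1$ diffeomorphism, for almost every $(\rho,\bb)$? The answer is yes if $d=1$, by Khanin--Koci\'c--Mazzeo \cite{KKM}. It is also yes if $\Lambda=0$, by Berk--Trujillo \cite{BT}, who extended a theorem of Cunha--Smania \cite{CS2} for bounded combinatorics. To our knowledge the remaining case, $d\ge2$ and $\Lambda\ne0$, has been open even for bounded combinatorics.

Our approach has a parallel in three-dimensional geometry. In \cite{D}, Danciger studied the solutions of Thurston's gluing equations in which every shape parameter is real. For a punctured torus bundle he began with the solution obtained by projecting the fiber along an invariant irrational foliation. He then showed, from the signs in the equations, that it lies on a curve of real solutions parameterized by the length of the puncture. Such solutions assign cross ratios to quadruples of leaves. So does a piecewise M\"obius circle map, whose break sizes play the role of puncture lengths. We fix the foliation and the puncture lengths, and regard the real shapes as the unknowns of a gluing equation. The advantage is that all solutions have the same type by construction.

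Our main result is that with two or more punctures this equation can have many solutions. Each large partial quotient of $\rho$ of the right parity, at which the punctures are suitably placed, admits two very different geometries. One may choose between them independently at infinitely many scales. Hence the answer to the rigidity problem is no, already for two arbitrarily small breaks.

\subsection{Non-rigidity results}\label{intro-results}

Assume that $\Lambda\neq0$ and that at least two break sizes have the sign of $\Lambda$. We label these $u_1$ and $u_2$. Conjugating by $x\mapsto-x$ changes the type $(\rho,\bb,\uu)$ into $(1-\rho,-\bb,-\uu)$, so it is enough to treat $\Lambda>0$.

We record the geometry of $f=hRh^{-1}$ by its \emph{length measure} $m(A)=|h(A)|$, where $|\cdot|$ is Lebesgue measure. Write $\|y\|$ for the distance from $y\in\TT$ to $0$. A positive integer $q$ is a \emph{fan} for $\rho$ if there is an integer $p$, coprime to $q$, with $0<q(q\rho-p)<1/2$. The \emph{length} of the fan is
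\[
L=\frac1{q(q\rho-p)}.
\]
The name is taken from layered triangulations \cite{Gu,D}, where a large partial quotient appears as a long fan of tetrahedra. Given $\yy\in\TT^d$, we call $q$ a \emph{$(\yy,\eps)$-fan} for $(\rho,\bb)$ if $L>1/\eps$ and $\|qb_i-y_i\|<\eps$ for all $i$.

Everything else in the paper is deduced from the following theorem, which is proved in Section~\ref{several}.

\begin{Theorem}\label{thm:solutions}
Suppose $\Lambda,u_1,u_2>0$. There are points $0=y_1<y_2<\dots<y_d<1$ and closed arcs $Z^0\subset(0,y_2)$, $Z^1\subset(y_2,1)$ such that the following holds for every $\theta>0$ and all sufficiently small $\eps>0$.

If $(\rho,\bb)$ has infinitely many $(\yy,\eps)$-fans, then among them there is a sequence $Q_1<Q_2<\cdots$ such that for every $\omega\in\{0,1\}^{\NN}$ there is a piecewise M\"obius map $f_\omega$ of type $(\rho,\bb,\uu)$ whose length measure satisfies
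\begin{equation}\label{eq:main}
m_\omega\{x\in A: Q_kx\notin Z^{\omega_k}\}\ \le\ \theta\, m_\omega\big(A+[0,1/Q_k]\big)
\end{equation}
for every $k$ and every arc $A$.
\end{Theorem}

In words, the sequence $\omega$ decides where almost all of the length lies at each scale $1/Q_k$. Recall that a homeomorphism of $\TT$ is \emph{singular} if its derivative vanishes almost everywhere.

\begin{Theorem}\label{thm:nonrigid}
Suppose that $\Lambda\ne0$ and that at least two of the $u_i$ have the sign of $\Lambda$. There is a residual set $\mathcal G\subset\TT\times\TT^{d-1}$ of full Lebesgue measure with the following property. For each $(\rho,\bb)\in\mathcal G$ there is a continuum of piecewise M\"obius maps of type $(\rho,\bb,\uu)$ such that the conjugacy between any two of them is singular. They represent a continuum of $C^1$ conjugacy classes. The set $\mathcal G$ contains points with $\rho$ a quadratic irrational and all $b_i$ rational.
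\end{Theorem}

At the points in the last sentence, $|k|\,\|k\rho+b_i-b_j\|$ is bounded away from zero for $k\ne0$. So assuming bounded type does not restore rigidity.

\subsection{Renormalization}

Let $p_n/q_n$ be the convergents of $\rho$, and let $\Delta_n$ be the image under $h$ of the interval between $0$ and $q_n\rho-p_n$. The $n$-th \emph{renormalization} of $f$ is the pair of maps $f^{q_n}|_{\Delta_{n-1}}$ and $f^{q_{n-1}}|_{\Delta_n}$, written in the affine coordinate in which $c_1=0$ and $\Delta_{n-1}=[-1,0]$. For one break, the renormalizations of two maps of the same type approach each other exponentially fast, for every irrational $\rho$ \cite{KK2}. For several breaks, even the positions of their break points need not approach each other.

\begin{Theorem}\label{thm:renorm}
The maps in Theorem~\ref{thm:nonrigid} may be chosen so that, for any two of them, the following holds for infinitely many $n$. The arc $\Delta_{n-1}$ contains a point $f^{-j}(c_2)$ with $0\le j<q_n$, and the renormalized positions of this point for the two maps differ by at least $1/2$.
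\end{Theorem}

Thus the maps of a typical type do not lie on a single stable manifold of renormalization.

\subsection{Some related literature}

Khanin--Vul \cite{KV} discovered that the renormalizations of a map with a break approach a family of M\"obius maps. The rigidity theory for one break was developed in \cite{KKh,KT,KK2,KKM}. Khanin--Koci\'c \cite{KK1} showed that $C^1$ rigidity fails for some exceptional rotation numbers. Those form a null set, and the renormalizations in their examples still approach each other.

For several breaks, convergence to a M\"obius family was proved by Cunha--Smania \cite{CS1} and by Ghazouani--Khanin \cite{GK}. The latter identified this family with part of a relative $\mathrm{PSL}(2,\RR)$ character variety of the $d$-holed torus, and the dictionary between breaks and punctures is theirs. The closest results to ours are the positive theorems \cite{CS2,BT} for $\Lambda=0$. Theorem~\ref{thm:nonrigid} shows that this hypothesis cannot simply be removed. Singular conjugacies were known between maps whose break data \emph{differ}; see \cite{AM} and the references there. For the parallel theory of generalized interval exchanges, see \cite{MMY,GU}.

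Our setup resembles \cite{D} in solving for real shapes with prescribed puncture lengths, but our proofs do not quote its theorems. The conformal measures below are of the kind studied by Douady--Yoccoz \cite{DY}. The equation that appears in a long fan is a one-dimensional relative of the mean field equation of \cite{CLMP}. Adding an auxiliary term and then showing that it vanishes at a fixed point is a standard device in the Leray--Schauder method.

\bigskip
\noindent{\bf Organization of the paper.}
Sections~\ref{gluing} and~\ref{fans} apply to any break sizes with $\Lambda>0$. The first sets up the gluing equation and the second estimates its solutions in a fan. Section~\ref{nonrigid} deduces Theorem~\ref{thm:nonrigid} from Theorem~\ref{thm:solutions}. Section~\ref{several} uses the presence of two positive breaks to prove Theorem~\ref{thm:solutions}, and Section~\ref{renorm} proves Theorem~\ref{thm:renorm}. Standard facts about continued fractions are recalled where needed; see \cite{EW,H}.

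\section{The gluing equation and the map $f_m$}\label{gluing}

Fix an irrational $\rho$, distinct \emph{marked points} $b_1=0,b_2,\dots,b_d$, and non-zero $u_i$ with $\Lambda>0$. Put
\[
\gamma=e^{\Lambda/2}-1,\qquad V=\Lambda+\sum_i|u_i|.
\]
Unless stated otherwise, a measure is a Borel probability measure on $\TT$. For a bounded Borel function $\phi$, write $S_N\phi=\sum_{j=0}^{N-1}\phi\circ R^j$. A measure $m$ is \emph{$\phi$-conformal} if $m(RA)=\int_Ae^\phi\,dm$ for all Borel sets $A$. In that case
\begin{equation}\label{eq:iterate}
m(R^NA)=\int_Ae^{S_N\phi}\,dm .
\end{equation}
The support of such a measure is invariant under $R$, so it is all of $\TT$.

We will use the Denjoy--Koksma inequality \cite[Ch.~VI]{H}: if $\psi$ has Lebesgue mean zero and total variation at most $V$ on $\TT$, then
\begin{equation}\label{eq:DK}
|S_{q_n}\psi|\le V\quad\text{for all }n.
\end{equation}

For a non-atomic measure $m$ and $x\in[0,1)$, let $h_m(x)=m[0,x]$ and
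\begin{equation}\label{eq:psi}
\psi_m(x)=\sum_{i=2}^du_i\mathbf 1_{[b_i,1)}(x)-2\log\big(1+\gamma h_m(x)\big)+C_m ,
\end{equation}
where the constant $C_m$ makes the Lebesgue mean zero. As a function on $\TT$, $\psi_m$ is right continuous. Its jump at $0$ is $\Lambda-\sum_{i\ge2}u_i=u_1$. Hence its distributional derivative is
\begin{equation}\label{eq:dpsi}
d\psi_m=\sum_{i=1}^du_i\delta_{b_i}-\Lambda\hat m,\qquad
\hat m=\frac{2\gamma}{\Lambda(1+\gamma h_m)}\,m .
\end{equation}
Here $\hat m$ is a probability measure, so $\psi_m$ has total variation $V$. The density of $\hat m$ with respect to $m$ lies between two positive constants that depend only on $\Lambda$.

\begin{Definition}
A \emph{solution of the gluing equation} is a non-atomic measure $m$ that is $\psi_m$-conformal.
\end{Definition}

\begin{Proposition}\label{prop:map}
If $m$ is a solution, then $f_m=h_mRh_m^{-1}$ is a piecewise M\"obius map of type $(\rho,\bb,\uu)$ with length measure $m$. If $m$ and $m'$ are mutually singular solutions, then the conjugacy between $f_m$ and $f_{m'}$ is singular.
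\end{Proposition}

\begin{proof}
Since $m$ has full support and no atoms, $h_m$ is a homeomorphism of $\TT$ that carries $m$ to Lebesgue measure. Conformality then says that $|f_m(B)|=\int_B\exp(\psi_m\circ h_m^{-1})$ for all Borel $B$. So $f_m$ is absolutely continuous. On each arc of $[0,1]$ between the points $c_i=h_m(b_i)$, its derivative at $s$ is a constant multiple of $(1+\gamma s)^{-2}$. Therefore each branch lifts to a M\"obius map, and by \eqref{eq:dpsi} the break at $c_i$ has size $u_i$.

The conjugacy between $f_m$ and $f_{m'}$ is $h_{m'}h_m^{-1}$. Its distributional derivative is $(h_m)_*m'$, while Lebesgue measure is $(h_m)_*m$. This gives the second statement.
\end{proof}

All the maps $f_m$ belong to one explicit $d$-parameter family, with parameters $f_m(0)$ and $c_2,\dots,c_d$. The projective nature of \eqref{eq:psi} enters our proofs through the following identity.

\begin{Proposition}\label{prop:shape}
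Let $m$ be non-atomic and let $I=[x,x']$ be an arc containing no marked point. Then
\[
\int_Ie^{\psi_m}\,dm=e^{\psi_m(x)/2}\,e^{\psi_m(x')/2}\,m(I).
\]
\end{Proposition}

\begin{proof}
Change variables by $h_m$ and use
\[
\int_s^{s'}\frac{d\xi}{(1+\gamma\xi)^2}=\frac{s'-s}{(1+\gamma s)(1+\gamma s')}.\qedhere
\]
\end{proof}

\begin{Remark}
This identity explains the name of the equation. To an ordered quadruple $T=(x_1,x_2,x_3,x_4)$ in an arc, a solution $m$ assigns the collapsed ideal tetrahedron with real shape parameter
\[
z_m(T)=\frac{m[x_1,x_3]\;m[x_2,x_4]}{m[x_1,x_4]\;m[x_2,x_3]}.
\]
If the arc contains no marked point, the endpoint factors in Proposition~\ref{prop:shape} cancel and $z_m(RT)=z_m(T)$. So the shapes match along the leaves of the suspension of $R$. Around the puncture at $b_i$ they match up to a M\"obius map with multiplier $e^{u_i}$.
\end{Remark}

\section{General estimates in a fan}\label{fans}

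Let $q$ be a fan of length $L$, and put $\eta=q\rho-p$, so that $q\eta=1/L$. Let $\pi:\TT\to\TT$ be the covering $\pi(x)=qx$. The map $R^q$ is translation by $\eta$. In the coordinate $y=\pi(x)$, the map $R$ becomes translation by $\eta$ and $R^q$ becomes translation by $1/L$.

\subsection{The potential of a fan}

Let $K$ be the even function on $\TT$ given by $K(y)=(y^2-y)/2$ for $0\le y\le1$. We take $K'$ to be right continuous, so $K'(y)=y-1/2$ on $[0,1)$. Then
\begin{equation}\label{eq:K}
|K'|\le\tfrac12,\qquad K''=1-\delta_0,\qquad K(0)-K(y)\ge\tfrac14\|y\|,\qquad
\sum_{j=0}^{q-1}K'\Big(x+\frac jq\Big)=K'(qx).
\end{equation}
For $\yy\in\TT^d$ define
\[
\Psi_\yy(y)=-\sum_iu_iK(y-y_i),\qquad\text{so that}\qquad \Psi_\yy''=\sum_iu_i\delta_{y_i}-\Lambda .
\]
The \emph{potential} of a non-atomic measure $m$ in the fan $q$ is
\[
\Phi=\Psi_{q\bb}+\Lambda\,K*\nu,\qquad\text{where }\nu=\pi_*\hat m .
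\]
It is Lipschitz with constant $V/2$. We write $\Phi'$ for its right derivative.

\begin{Proposition}\label{prop:average}
Let $x\in\TT$ and $y=\pi(x)$.
\begin{enumerate}
\item[(1)] If the arc $[y,y+1/L]$ contains none of the points $qb_i$, then
\[
|S_q\psi_m(x)-\Phi'(y)|\le\Lambda\,\nu[y,y+1/L].
\]
\item[(2)] For every integer $0\le N\le L$,
\[
\big|S_{Nq}\psi_m(x)-L\big(\Phi(y+N/L)-\Phi(y)\big)\big|\le V .
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
We have $\psi_m=-\sum_iu_iK'(\cdot-b_i)+\Lambda K'*\hat m$, because both sides are right continuous, have mean zero, and have derivative \eqref{eq:dpsi}. Since $p$ is coprime to $q$, the last identity in \eqref{eq:K} gives
\begin{equation}\label{eq:sum}
\sum_{j=0}^{q-1}\psi_m(x+jp/q)=\Phi'(qx).
\end{equation}

For (1), note that $R^jx=x+jp/q+j\eta/q$. For $0\le j<q$, the arcs from $x+jp/q$ to $R^jx$ lie in distinct components of $\pi^{-1}[y,y+1/L]$. That set contains no marked point, so its $|d\psi_m|$-measure is $\Lambda\nu[y,y+1/L]$. Comparing $S_q\psi_m(x)$ with \eqref{eq:sum} term by term proves (1).

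For (2), consider the arcs
\[
I_{j,l}=x+jp/q+[\,l\eta,(l+1)\eta),\qquad 0\le j<q,\quad 0\le l<N.
\]
They are disjoint because $N\eta\le1/q$, and $R^{lq+j}x\in I_{j,l}$. Replace each term $\psi_m(R^{lq+j}x)$ by the Lebesgue average of $\psi_m$ over $I_{j,l}$. This changes the sum by at most $V$. By \eqref{eq:sum}, the new sum is
\[
\frac1\eta\int_0^{N\eta}\Phi'(y+qs)\,ds=L\big(\Phi(y+N/L)-\Phi(y)\big).\qedhere
\]
\end{proof}

\subsection{Pinned solutions}

To steer a solution, we add a term that attracts the measure to the points lying over a chosen $z\in\TT$. Put
\[
\Gamma(y)=-V\|y-z\|,\qquad g(x)=g_{q,z}(x)=L\big(\Gamma(qx+\eta)-\Gamma(qx)\big).
\]
The function $g$ is continuous, and $S_Ng(x)=L\big(\Gamma(qx+qN\rho)-\Gamma(qx)\big)$. Since $\|qN\rho\|$ is at most $N\eta$ and at most $q\|N\rho\|$, we get
\begin{equation}\label{eq:g}
|S_Ng|\le V\min\Big(\frac Nq,\ \frac{\|N\rho\|}{\eta}\Big).
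\end{equation}

\begin{Definition}
Let $t\in[0,1]$ and $\sigma\ge0$. A non-atomic measure $m$ is a \emph{pinned solution} at $(q,z)$, with \emph{strength} $t$ and \emph{error} $\sigma$, if it is $(\psi_m+tg+w)$-conformal for some continuous function $w$ with $|w|\le\sigma/q$. We then write $\Phi_t=\Phi+t\Gamma$.
\end{Definition}

A solution of the gluing equation is a pinned solution with $t=\sigma=0$.

\begin{Proposition}\label{prop:concentrate}
Let $m$ be a pinned solution. For $s>0$ let
\[
B_s=\{x:\Phi_t(qx)\le\max\Phi_t-s\}.
\]
Then for every arc $A$, including $A=\TT$,
\[
m(A\cap B_s)\le(L+1)\,e^{3V-(s-\sigma)L}\;m\big(A+[0,1/q]\big).
\]
\end{Proposition}

\begin{proof}
Let $y_*$ be a maximum point of $\Phi_t$. For each $x$, let $N(x)$ be the least integer $N\in[0,L]$ with $\|qx+N/L-y_*\|\le1/L$. The function $\Phi_t$ is Lipschitz with constant $3V/2$. By Proposition~\ref{prop:average}(2), for $x\in B_s$ and $N=N(x)$,
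\begin{align*}
S_{Nq}(\psi_m+tg+w)(x)&\ge L\big(\Phi_t(qx+N/L)-\Phi_t(qx)\big)-V-\sigma L\\
&\ge(s-\sigma)L-3V .
\end{align*}
Let $A_N=\{x\in A\cap B_s:N(x)=N\}$. Then $R^{Nq}A_N=A_N+N\eta$ is contained in $A+[0,1/q]$. So \eqref{eq:iterate} gives $m(A_N)\le e^{3V-(s-\sigma)L}\,m(A+[0,1/q])$. There are at most $L+1$ values of $N$.
\end{proof}

Thus the measure concentrates where its potential is largest. Since $K$ is largest at $0$, the potential is in turn raised where the measure concentrates. This feedback is the source of non-uniqueness.

\begin{Example}[Two equal breaks]\label{ex:picture}
The following picture is only for orientation. Take $u_1=u_2=u>0$, $b_2=1/2$, $q=1$ and $\rho=1/L$ small. An orbit must spend about $L/2$ steps on each of the two arcs between the breaks. One arc can occupy almost the whole circle, with $f'$ decreasing along it from about $e^u$ to about $e^{-u}$. The other arc is then exponentially short, and $f$ acts on it almost as a translation. Either arc can be the long one.
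\end{Example}

\section{Non-rigidity via real solutions}\label{nonrigid}

In this section we assume Theorem~\ref{thm:solutions} and prove Theorem~\ref{thm:nonrigid}. By the reflection in Section~\ref{intro-results}, we may take $\Lambda,u_1,u_2>0$. Fix $\theta=e^{-2V}/12$, which is less than $1/4$. Fix $\eps<1/2$ small enough for Theorem~\ref{thm:solutions}, and also so small that
\begin{equation}\label{eq:separate}
[y_2-2\eps,\,y_2+2\eps]\ \text{ is disjoint from }\ Z^0\cup Z^1\cup[0,2\eps]\ \text{ in }\TT.
\end{equation}
Let $\mathcal G$ be the set of $(\rho,\bb)$, with $\rho$ irrational and the $b_i$ distinct, that have infinitely many $(\yy,\eps)$-fans.

\begin{Proposition}\label{prop:generic}
The set $\mathcal G$ is residual and has full measure. It contains points with $\rho$ quadratic and $\bb$ rational.
\end{Proposition}

\begin{proof}
That a given $q$ is a $(\yy,\eps)$-fan is an open condition on $(\rho,\bb)$. So $\mathcal G$ is a $G_\delta$ set.

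Write $\rho=[0;a_1,a_2,\dots]$. For even $n$ we have $0<q_n(q_n\rho-p_n)<1/a_{n+1}$. The square of the Gauss map is ergodic, so for almost every $\rho$ there are infinitely many even $n$ with $a_{n+1}>1/\eps$. Fix such a $\rho$. By Weyl's metric theorem \cite[Ch.~1, \S4]{KN}, for any increasing sequence of integers $q$ and almost every $(b_2,\dots,b_d)$, the points $(qb_2,\dots,qb_d)$ are equidistributed in $\TT^{d-1}$. Apply this to the denominators $q_n$ just found. By Fubini's theorem $\mathcal G$ has full measure. In particular it is dense, hence residual.

Finally, choose distinct rationals $b_1=0,b_2,\dots,b_d$ with $\|b_i-y_i\|<\eps$. Let $a>1/\eps$ be a multiple of all their denominators, and let $\rho=[0;a,a,a,\dots]$. From $q_{n+1}=aq_n+q_{n-1}$ we get $q_n\equiv1\pmod a$ for even $n$. Each of these $q_n$ is a $(\yy,\eps)$-fan.
\end{proof}

\begin{Proposition}\label{prop:singular}
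Let $(\rho,\bb)\in\mathcal G$. If $\omega$ and $\omega'$ differ in infinitely many places, then $m_\omega$ and $m_{\omega'}$ are mutually singular.
\end{Proposition}

\begin{proof}
Let $E_k=\{x:Q_kx\notin Z^{\omega_k}\}$, and define $E_k'$ in the same way using $\omega'$. Since $m_\omega$ has no atoms, \eqref{eq:main} gives $\limsup_km_\omega(A\cap E_k)\le\frac14m_\omega(A)$ for every arc $A$. Hence
\[
\limsup_{k\to\infty}\int_{E_k}\phi\,dm_\omega\le\frac14\int\phi\,dm_\omega
\]
for non-negative step functions $\phi$. By approximation, the same holds for all non-negative $\phi\in L^1(m_\omega)$. The corresponding statement holds for $\omega'$.

Let $\mu$ be a finite positive measure that is absolutely continuous with respect to both $m_\omega$ and $m_{\omega'}$. Then $\limsup\mu(E_k)$ and $\limsup\mu(E'_k)$ are at most $\mu(\TT)/4$. The arcs $Z^0$ and $Z^1$ are disjoint, so $E_k\cup E_k'=\TT$ whenever $\omega_k\neq\omega_k'$. Thus $\mu(\TT)\le\mu(\TT)/2$, and $\mu=0$.
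\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonrigid}]
Choose a continuum of sequences $\omega$, any two of which differ in infinitely many places. By Proposition~\ref{prop:singular} and the last paragraph of the proof of Proposition~\ref{prop:map}, the conjugacy between any two of the maps $f_\omega=h_\omega Rh_\omega^{-1}$ is singular.

Suppose $H$ is any $C^1$ diffeomorphism conjugating $f_\omega$ to $f_{\omega'}$. It sends the set of breaks to the set of breaks. So $h_{\omega'}^{-1}Hh_\omega$, which commutes with $R$, is a rotation preserving $\{b_1,\dots,b_d\}$. There are at most $d$ such rotations. If, for a fixed $\omega$, the same rotation occurred for two different sequences $\omega'$ and $\omega''$, then $h_{\omega''}h_{\omega'}^{-1}$ would be a $C^1$ diffeomorphism, which it is not. Hence each $C^1$ conjugacy class contains at most $d$ of our maps. Proposition~\ref{prop:generic} gives the remaining claims.
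\end{proof}

\section{Tori with several punctures}\label{several}

We now prove Theorem~\ref{thm:solutions}, so assume $\Lambda,u_1,u_2>0$. There are four steps.
\begin{enumerate}
\itemsep0em
\item We find a configuration $\yy$ for which $\Psi_\yy$ has two maximum points.
\item We describe the limits of pinned solutions as the length of the fan tends to infinity.
\item We show that a pinned solution which is roughly concentrated at either maximum point is sharply concentrated there.
\item We pin infinitely many fans at once, and use the third step to show that every pin has strength zero.
\end{enumerate}

\subsection{A potential with two maxima}

\begin{Proposition}\label{prop:two}
There are $0=y_1<y_2<\dots<y_d<1$ such that $\Psi_\yy$ attains its maximum both at a point $z^0\in(0,y_2)$ and at a point $z^1\in(y_2,1)$.
\end{Proposition}

\begin{proof}
The set of configurations ordered in this way is convex. On it, the function
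\[
\yy\longmapsto\max_{[0,y_2]}\Psi_\yy-\max_{[y_2,1]}\Psi_\yy
\]
is continuous. If $y_2,\dots,y_d$ all tend to $0$, or all tend to $1$, then $\Psi_\yy\to-\Lambda K$ uniformly. The displayed function tends to $-\Lambda/8$ in the first case and to $\Lambda/8$ in the second. So it vanishes at some $\yy$, and the maximum of this $\Psi_\yy$ is attained in both closed arcs. It is not attained at $y_1$ or $y_2$, because $\Psi_\yy'$ jumps upward there.
\end{proof}

\begin{Example}[Two breaks]
If $d=2$, we may take $\yy=(0,1/2)$. Then $\Psi_\yy$ is even, with maxima at $z^0=u_1/(2\Lambda)$ and $z^1=1-z^0$. When $u_1=u_2$, these correspond to the two choices of long arc in Example~\ref{ex:picture}.
\end{Example}

Fix $\yy$, $z^0$ and $z^1$ as in Proposition~\ref{prop:two}, and write $\Psi=\Psi_\yy$. Choose $0<r<1/4$ so that each of the arcs
\[
Z^0=[z^0-r,z^0+r],\qquad Z^1=[z^1-r,z^1+r]
\]
contains no $y_i$, except possibly at its center. Then $Z^0\subset(0,y_2)$ and $Z^1\subset(y_2,1)$.

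In what follows $z$ is one of $z^0,z^1$, and $Z$ is the corresponding arc. If $z=y_i$, then $u_i<0$, since $z$ is a maximum point. For a measure $\nu$ put
\[
D_z(\nu)=\int\|y-z\|\,d\nu(y).
\]
By \eqref{eq:K} we have $|K*\nu-K(\cdot-z)|\le D_z(\nu)/2$. As $\Psi(z)=\max\Psi$, it follows that for all $y$,
\begin{equation}\label{eq:gap}
(\Psi+\Lambda K*\nu)(z)-(\Psi+\Lambda K*\nu)(y)\ \ge\ \Lambda\Big(\tfrac14\|y-z\|-D_z(\nu)\Big).
\end{equation}

\subsection{Limits of long fans}\label{limits}

Consider a sequence of data $(\eps,\rho,\bb,q,t,m)$ with $\eps\to0$, in which $q$ is a $(\yy,\eps)$-fan for $(\rho,\bb)$ and $m$ is a pinned solution at $(q,z)$ with strength $t$ and error $\eps$. Only $\uu$, $\yy$ and $z$ are held fixed, and we omit the index of the sequence. Thus $L\to\infty$ and $q\bb\to\yy$.

After passing to a subsequence, $t\to t_\infty$ and $\nu=\pi_*\hat m\to\nu_\infty$ weakly. The potentials $\Phi_t$ are uniformly Lipschitz, so they converge uniformly to
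\[
\Phi_\infty=\Psi+\Lambda K*\nu_\infty+t_\infty\Gamma .
\]
The second derivative of this function is
\begin{equation}\label{eq:second}
\Phi_\infty''=\sum_iu_i\delta_{y_i}+2t_\infty V(\delta_{z+1/2}-\delta_z)-\Lambda\nu_\infty .
\end{equation}

\begin{Lemma}\label{lem:support}
Every point in the support of $\nu_\infty$ is a maximum point of $\Phi_\infty$.
\end{Lemma}

\begin{proof}
Let $U$ be an open set on which $\Phi_\infty\le\max\Phi_\infty-2s$, where $s>0$. Eventually $\pi^{-1}U\subset B_s$. By Proposition~\ref{prop:concentrate}, $m(\pi^{-1}U)\to0$. Since $\hat m$ is uniformly comparable to $m$, we get $\nu(U)\to0$. Hence $\nu_\infty(U)=0$.
\end{proof}

The next lemma reflects the fact that a M\"obius map has reciprocal multipliers at its two fixed points.

\begin{Lemma}\label{lem:balance}
Let $y_0$ be an isolated point of the support of $\nu_\infty$, different from $z$, $z+1/2$ and $y_1,\dots,y_d$. Then
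\[
\Phi_\infty'(y_0-)+\Phi_\infty'(y_0+)=0 .
\]
\end{Lemma}

\begin{proof}
Choose $\alpha>0$ so that the arc $W=[y_0-2\alpha,y_0+2\alpha]$ contains none of the listed points and no other point of the support. By \eqref{eq:second}, $\Phi_\infty$ is affine on each half of $W$. We may assume that $1/L<\alpha$ and that no $qb_i$ lies in $W$. Put
\[
J=[y_0-\alpha,y_0+\alpha],\qquad J_\pm=[y_0\pm\alpha,\ y_0\pm\alpha+1/L].
\]
By weak convergence, $\nu(J_\pm)\to0$ and $\nu(J)\to\nu_\infty\{y_0\}>0$. So $m(\pi^{-1}J_\pm)\to0$, while $m(\pi^{-1}J)$ stays bounded away from zero.

Let $I$ run over the $q$ components of $\pi^{-1}J$. Since $R^qI=I+\eta$,
\[
\sum_I|m(R^qI)-m(I)|\le m(\pi^{-1}J_-)+m(\pi^{-1}J_+)=o\Big(\sum_Im(I)\Big).
\]
Hence we can choose a component $I=[x_-,x_+]$ at each stage so that
\begin{equation}\label{eq:ratio}
m(R^qI)/m(I)\to1 .
\end{equation}

For $0\le j\le q$, the arc $\pi(R^jI)=J+j\eta$ lies in $W$, and $\Gamma$ is affine on $W$. So for $0\le j<q$ the arc $R^jI$ contains no marked point, and on this arc $g$ equals the constant $L\eta\,\Gamma'(y_0)=\Gamma'(y_0)/q$. By conformality and Proposition~\ref{prop:shape},
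\[
\left|\log\frac{m(R^{j+1}I)}{m(R^jI)}-\frac{\psi_m(R^jx_-)+\psi_m(R^jx_+)}2-\frac{t\,\Gamma'(y_0)}q\right|\le\frac\eps q .
\]
Summing over $j$ and using \eqref{eq:ratio}, we find that
\[
S_q\psi_m(x_-)+S_q\psi_m(x_+)+2t\,\Gamma'(y_0)\to0 .
\]

By Proposition~\ref{prop:average}(1), $S_q\psi_m(x_\pm)-\Phi'(y_0\pm\alpha)\to0$. The points $y_0\pm\alpha$ are neither atoms of $\nu_\infty$ nor among the $y_i$, and $K'$ is bounded and continuous away from $0$. Therefore
\[
\Phi'(y_0\pm\alpha)\to(\Psi+\Lambda K*\nu_\infty)'(y_0\pm\alpha).
\]
We conclude that $\Phi_\infty'(y_0-\alpha)+\Phi_\infty'(y_0+\alpha)=0$. This is the claim, since $\Phi_\infty$ is affine on each half of $W$.
\end{proof}

\subsection{Rough concentration implies sharp concentration}

\begin{Proposition}\label{prop:improve}
The following holds for all sufficiently small $\eps$, depending only on $\uu$, $\yy$, $z^0$, $z^1$ and $r$. Let $q$ be a $(\yy,\eps)$-fan for $(\rho,\bb)$, let $z\in\{z^0,z^1\}$, and let $m$ be a pinned solution at $(q,z)$ with strength $t$ and error $\eps$. Put $\nu=\pi_*\hat m$. If $t=1$ or $D_z(\nu)\le r/10$, then $D_z(\nu)<r/20$.
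\end{Proposition}

\begin{proof}
Suppose not. Then there is a sequence as in Section~\ref{limits} whose limit has $D_z(\nu_\infty)\ge r/20$, and has $t_\infty=1$ or $D_z(\nu_\infty)\le r/10$. We obtain a contradiction by showing that $\nu_\infty=\delta_z$.

Suppose $t_\infty=1$. Since $\Psi+\Lambda K*\nu_\infty$ is Lipschitz with constant $V/2$, the only maximum point of $\Phi_\infty$ is $z$. Lemma~\ref{lem:support} then gives $\nu_\infty=\delta_z$.

Suppose instead that $D_z(\nu_\infty)\le r/10$. The function $\Gamma$ is largest at $z$, so by \eqref{eq:gap} every maximum point of $\Phi_\infty$ lies within $2r/5$ of $z$. By Lemma~\ref{lem:support}, so does the support of $\nu_\infty$. On $Z$, the first two terms of \eqref{eq:second} contribute only a non-positive atom at $z$. Hence
\begin{equation}\label{eq:concave}
\Phi_\infty''\le-\Lambda\nu_\infty\le0\quad\text{on }Z .
\end{equation}
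Assume that the rightmost point $y_0$ of the support lies strictly to the right of $z$. There are two cases.

First, the support may contain another point $y'<y_0$. Both points are maxima of $\Phi_\infty$, which is concave on $Z$, so $\Phi_\infty$ is constant on $[y',y_0]$. By \eqref{eq:concave}, $\nu_\infty$ vanishes on $(y',y_0)$. Thus $y_0$ is isolated in the support and $\Phi_\infty'(y_0-)=0$. Lemma~\ref{lem:balance} gives $\Phi_\infty'(y_0+)=0$. Then $\nu_\infty\{y_0\}=0$ by \eqref{eq:second}, which is impossible at an isolated point of the support.

Second, we may have $\nu_\infty=\delta_{y_0}$. Since $K'(0-)+K'(0+)=0$, Lemma~\ref{lem:balance} now reads $\Psi'(y_0)=t_\infty V\ge0$. But $\Psi'(z+)\le0$ and $\Psi''=-\Lambda$ on $(z,z+r]$, so $\Psi'(y_0)<0$. This is again a contradiction.

So the support has no point to the right of $z$. The same argument, applied to the leftmost point, shows that it has none to the left.
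\end{proof}

\subsection{Solving in infinitely many fans}

Let $\theta>0$ be given and put $s=\Lambda r/10$. Take $\eps$ small enough for Proposition~\ref{prop:improve}, and so small that
\begin{equation}\label{eq:small}
V\eps\le s,\qquad (L+1)e^{3V-sL}\le\theta\quad\text{for all }L>1/\eps .
\end{equation}
Suppose $(\rho,\bb)$ has infinitely many $(\yy,\eps)$-fans. Among them choose $2\le Q_1<Q_2<\cdots$, growing so fast that
\begin{equation}\label{eq:sparse}
\sum_{l>k}\frac V{Q_l}\le\frac\eps{Q_k}\quad\text{for all }k .
\end{equation}
Fix $\omega\in\{0,1\}^\NN$. Let $z_k=z^{\omega_k}$ and $g_k=g_{Q_k,z_k}$. By \eqref{eq:g}, $|g_k|\le V/Q_k$. So for any $\mathbf t\in[0,1]^\NN$, the series $g_{\mathbf t}=\sum_kt_kg_k$ converges uniformly to a continuous function.

Put $\eta_n=|q_n\rho-p_n|$. We use the following standard facts:
\[
q_{n+2}\ge2q_n,\qquad \eta_{n+2}\le\eta_n/2,\qquad \|j\rho\|\ge\eta_{n-1}>\eta_n\ \text{ for }0<j<q_n .
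\]
By Legendre's theorem, the fraction $p/q$ of any fan is a convergent. So \eqref{eq:g} gives
\begin{equation}\label{eq:allscales}
|S_{q_n}g_{\mathbf t}|\le V\Big(\sum_{l\ge n}\frac{q_n}{q_l}+\sum_{l<n}\frac{\eta_n}{\eta_l}\Big)\le8V .
\end{equation}

Let $\mathcal K$ be the set of measures $m$ such that $m(I)\le e^{9V}/n$ for every $n\ge1$ and every open arc $I$ with $|I|\le\eta_n$. This set is convex and weakly compact, and its elements have no atoms.

\begin{Lemma}\label{lem:exist}
For every non-atomic measure $m$ and every $\mathbf t\in[0,1]^\NN$, the set $\mathcal K$ contains a $(\psi_m+g_{\mathbf t})$-conformal measure.
\end{Lemma}

\begin{proof}
First let $\psi$ be continuous, with mean zero and total variation at most $V$, and put $\phi=\psi+g_{\mathbf t}$. By \eqref{eq:DK} and \eqref{eq:allscales}, $|S_{q_n}\phi|\le9V$ for all $n$. The map
\[
\mu\longmapsto \frac{R_*(e^\phi\mu)}{\int e^\phi\,d\mu}
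\]
is weakly continuous on the set of all measures. By the Schauder--Tychonoff theorem it has a fixed point $\mu$, which is $(\phi-c)$-conformal for some constant $c$. Then $e^{cq_n}=\int e^{S_{q_n}\phi}d\mu$ lies between $e^{-9V}$ and $e^{9V}$ for all $n$, so $c=0$.

Let $I$ be an open arc with $|I|\le\eta_n$. The arcs $R^{q_1}I,\dots,R^{q_n}I$ are disjoint, because the differences of the exponents are non-zero and less than $q_n$ in absolute value. Each has measure at least $e^{-9V}\mu(I)$. Hence $\mu\in\mathcal K$.

Now let $\psi$ run through mollifications of $\psi_m$. These have mean zero and variation at most $V$. They are uniformly bounded, and they converge to $\psi_m$ locally uniformly away from the marked points. A weak limit of the corresponding measures lies in $\mathcal K$, so it gives no mass to the marked points. We may therefore pass to the limit in the identity $R_*(e^\phi\mu)=\mu$.
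\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solutions}]
Choose a continuous function $\chi:\RR\to[0,1]$ that equals $0$ on $(-\infty,r/20]$ and $1$ on $[r/10,\infty)$. For $m\in\mathcal K$ define
\[
D_k(m)=\int\|Q_kx-z_k\|\,d\hat m(x),\qquad t_k(m)=\chi\big(D_k(m)\big),
\]
and
\[
\phi_m=\psi_m+\sum_kt_k(m)\,g_k .
\]
Thus the $k$-th pin is switched on only when $m$ fails to be concentrated over $z_k$. Let $\mathcal F(m)$ be the set of $\phi_m$-conformal measures in $\mathcal K$. It is convex. By Lemma~\ref{lem:exist}, both $\mathcal K$ and $\mathcal F(m)$ are non-empty.

We check that $\mathcal F$ has closed graph. Suppose $m_j\to m$ and $\mu_j\to\mu$ in $\mathcal K$, with $\mu_j\in\mathcal F(m_j)$. Since $m$ has no atoms, $h_{m_j}\to h_m$ uniformly. Hence $\psi_{m_j}\to\psi_m$ uniformly and $\hat m_j\to\hat m$ weakly. Then $t_k(m_j)\to t_k(m)$ for each $k$, and so $\phi_{m_j}\to\phi_m$ uniformly. The function $\phi_m$ is bounded and is continuous off a finite set, which is $\mu$-null. It follows that $R_*(e^{\phi_m}\mu)=\mu$, that is, $\mu\in\mathcal F(m)$.

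The Kakutani--Fan--Glicksberg theorem \cite{F,Gl} applies to a set-valued self-map of a non-empty compact convex set in a locally convex Hausdorff space. It says that there is a fixed point if the graph is closed and the values are non-empty and convex. So there is $m\in\mathcal K$ that is $\phi_m$-conformal.

We show by induction on $k$ that $D_k(m)<r/20$, and hence that $t_k(m)=0$. Assume this for all smaller indices. Then
\[
\phi_m=\psi_m+t_k(m)g_k+w,\qquad w=\sum_{l>k}t_l(m)g_l ,
\]
and $|w|\le\eps/Q_k$ by \eqref{eq:sparse}. So $m$ is a pinned solution at $(Q_k,z_k)$ with strength $t_k(m)$ and error $\eps$. By the choice of $\chi$, we have $t_k(m)=1$ or $D_k(m)\le r/10$. In either case Proposition~\ref{prop:improve} gives $D_k(m)<r/20$. This completes the induction.

Therefore $\phi_m=\psi_m$, and $m_\omega:=m$ solves the gluing equation. Let $f_\omega=f_m$ be the map given by Proposition~\ref{prop:map}.

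It remains to prove \eqref{eq:main}. Let $\Phi$ be the potential of $m$ in the fan $Q_k$. We have $|\Psi_{Q_k\bb}-\Psi|\le V\eps/2$. For $y\not\in Z^{\omega_k}$, inequalities \eqref{eq:gap} and \eqref{eq:small} give
\[
\Phi(z_k)-\Phi(y)\ \ge\ \Lambda\Big(\frac r4-\frac r{20}\Big)-V\eps\ \ge\ s .
\]
So $\{x:Q_kx\notin Z^{\omega_k}\}\subset B_s$. Proposition~\ref{prop:concentrate} with $t=\sigma=0$, together with \eqref{eq:small}, now gives \eqref{eq:main}.
\end{proof}

\section{Renormalizations that stay apart}\label{renorm}

We keep the choices of Section~\ref{nonrigid}; in particular $\Lambda>0$ and $\theta=e^{-2V}/12$. The case $\Lambda<0$ follows by reflection.

\begin{proof}[Proof of Theorem~\ref{thm:renorm}]
Fix $k$, and write $q=Q_k=q_n$, $\eta=\eta_n$ and $\eta'=\eta_{n-1}$. Since $q\rho-p>0$, the arc $\Delta_{n-1}$ is the image of $A=[-\eta',0]$. The identity $q\eta'+q_{n-1}\eta=1$ gives
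\[
1/2<1-1/L\le q\eta'<1 .
\]
So $\pi$ maps $A$ increasingly onto $[1-q\eta',1]\subset(0,1]$.

The arcs $R^jA$ with $0\le j<q$, together with the arcs $R^j[0,\eta]$ with $0\le j<q_{n-1}$, cover $\TT$; this is the usual dynamical partition. The arcs of the second kind project under $\pi$ into $[0,2/L]\subset[0,2\eps]$. By \eqref{eq:separate}, none of them contains $b_2$. So $b_2=R^jx_2$ for some $x_2\in A$ and $0\le j<q$, and
\[
\|qx_2-y_2\|\le j\eta+\|qb_2-y_2\|<2\eps .
\]
By \eqref{eq:separate} again, $A\cap\pi^{-1}Z^0$ lies to the left of $x_2$, and $A\cap\pi^{-1}Z^1$ lies to its right.

The map $R^{-q_{n-1}}$ is translation by $\eta'$, and $1/q<2\eta'$. Hence
\[
A+[0,1/q]\ \subset\ A\cup R^{-q_{n-1}}A\cup R^{-2q_{n-1}}A .
\]
By \eqref{eq:iterate} and \eqref{eq:DK}, the right side has $m_\omega$-measure at most $3e^{2V}m_\omega(A)$. So \eqref{eq:main} shows that $A\cap\pi^{-1}Z^{\omega_k}$ carries at least three quarters of $m_\omega(A)$.

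The renormalized position of $f_\omega^{-j}(c_2)$ is $-m_\omega[x_2,0]/m_\omega(A)$. It therefore lies in $[-1/4,0]$ if $\omega_k=0$, and in $[-1,-3/4]$ if $\omega_k=1$. Any two of our sequences $\omega$ differ for infinitely many $k$, and the theorem follows.
\end{proof}

Finally, suppose that $\Lambda>0$ and that only one $u_i$ is positive. Then $\Psi_\yy$ is strictly concave on the complement of one point, so it has a single maximum for every $\yy$, and our construction does not apply. Together with \cite{KKM,BT}, Theorem~\ref{thm:nonrigid} decides the rigidity problem for all other break sizes. This leaves the following question.

\begin{Question}
Suppose that $d\ge2$, that $\Lambda\neq0$, and that exactly one break size has the sign of $\Lambda$. Are maps of almost every type $C^1$ rigid?
\end{Question}

\end{document}
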